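\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\NM}{{\mathbb N}}
\newcommand{\QM}{{\mathbb Q}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\SM}{{\mathbb S}}
\newcommand{\XM}{{\mathbb X}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\oNM}{\overline{\mathbb N}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\spec}{{\rm Spec}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\per}{{\rm per}}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1: }}{\hfill$\Box$\par\vspace{.2cm}}

\begin{document}

\title{Spectral continuity and strong convergence\\ for complex hyperbolic lattices}
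\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Can the regular representation of a complex hyperbolic lattice be approximated in operator norm by finite dimensional unitary representations? The known results for hyperbolic manifolds of higher dimension rest on embeddings into right-angled Artin groups, and complex hyperbolic lattices have no such embedding. In this work the answer is shown to be positive for every arithmetic lattice of simplest type in ${\rm PU}(n,1)$, and for every cocompact arithmetic lattice in ${\rm PO}(n,1)$ with $n\geq 4$, $n\neq 7$. In particular their reduced $C^\ast$-algebras are MF. The representations are induced from random characters of congruence subgroups. As a consequence, the spectrum of a random flat line bundle over a compact congruence tower converges to the spectrum of the universal cover. The proof applies the principle that amenability forces spectral continuity to large finite clusters in Abelian covers. Their amenability is obtained from an Abel--Jacobi map.
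\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\noindent Let $\Gamma$ be a countable group with left regular representation $\lambda$. A sequence $(\rho_j)_{j\in\NM}$ of finite dimensional unitary representations of $\Gamma$ {\em converges strongly} whenever
$$\lim_{j\to\infty}\|\rho_j(a)\|=\|\lambda(a)\|\,,\hspace{2cm} a\in\CM[\Gamma]\,.$$
Equivalently, $\spec(\rho_j(a))$ converges to $\spec(\lambda(a))$ in the Hausdorff metric for every self-adjoint $a$. Such a sequence embeds $C^\ast_{red}(\Gamma)$ into a quotient $\prod_j M_{d_j}(\CM)/\bigoplus_j M_{d_j}(\CM)$, so that this algebra is MF in the sense of Blackadar and Kirchberg \cite{BK97}. It also produces optimal spectral gaps for Laplace operators \cite{HM23,MT23}. A survey can be found in \cite{Ma25}.

\vspace{.1cm}

\noindent A basic problem in this subject is to decide which lattices of simple Lie groups have such a sequence. Free groups do \cite{HT05}, while ${\rm SL}_4(\ZM)$ does not \cite{MS24}. Magee and Thomas \cite{MT23} treated all groups that virtually embed into a right-angled Artin group. These include the fundamental groups of closed hyperbolic $3$-manifolds and of closed real hyperbolic manifolds defined by quadratic forms. Their method cannot reach any lattice of ${\rm PU}(n,1)$ with $n\geq 2$. For cocompact lattices the embedding is excluded by a theorem of Py \cite{Py13}, and the other lattices contain a Heisenberg group. To the best of the author's knowledge, no lattice of ${\rm PU}(n,1)$, $n\geq2$, was known to have a strongly convergent sequence, or even an MF reduced $C^\ast$-algebra. The present paper settles both questions for all arithmetic lattices of simplest type.

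\subsection{Proving Strong Convergence: a Strategy}

\noindent The starting point is the work of Beckus, Bellissard and De Nittis \cite{BBdN18}, which builds on \cite{LR01}. They prove that spectra vary continuously with the underlying structure, provided the associated groupoid is {\em amenable}. The regular representation gives the lower semi-continuity of norms, and amenability gives the upper semi-continuity. One of the situations they have in view is the approximation by finite clusters.

\vspace{.1cm}

\noindent This principle cannot be applied to the finite quotients $\Gamma/\Gamma_j$ of a non-amenable group, because of the constant functions. It will be applied one level higher. Let $\chi$ be a random character of $\Gamma_j$ and let $\rho_\chi$ be the induced representation of $\Gamma$. The averaged trace of $\rho_\chi$ is a multiple of the canonical trace of $Q_j=\Gamma/[\Gamma_j,\Gamma_j]$. The norm of a matrix of size $d_j$ is determined, up to a factor close to $1$, by a moment of order much larger than $\log d_j$. Such a moment only sees a ball $\Omega_j\subseteq Q_j$ with radius comparable to this order. Hence it suffices to prove that the {\em clusters} $\Omega_j$ form an amenable sequence.

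\vspace{.1cm}

\noindent The difficulty is that these clusters wind many times around $\Gamma/\Gamma_j$, so they do not lift to $\Gamma$. However, a point of $\Omega_j$ remembers the homology class of the path leading to it. This class defines a harmonic $1$-form, the size of which indicates where the path has been. After normalization this gives a probability measure on the symmetric space, which changes little when the path is extended by one step. This is the required approximate invariant mean. Arithmeticity supplies enough harmonic forms, through Hecke operators.

\subsection{The Case of Complex Hyperbolic Lattices}

\noindent Let a Hermitian form in $n+1$ variables over a CM field be given, with signature $(n,1)$ at one Archimedean place and definite at the others. The integer points of its special unitary group define a lattice in ${\rm PU}(n,1)$. The lattices commensurable with one of these are called {\em arithmetic of simplest type}. For $n\geq2$ they include all non-cocompact arithmetic lattices, such as the Picard modular groups, and infinitely many commensurability classes of cocompact ones.

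\begin{theo}
\label{th-lattices}
Let $L$ be either

(i) an arithmetic lattice of simplest type in ${\rm PU}(n,1)$, $n\geq 2$, or

(ii) a cocompact arithmetic lattice in ${\rm PO}(n,1)$, $n\geq 4$, $n\neq 7$.

\noindent Then $L$ has a strongly convergent sequence of finite dimensional unitary representations with finite images. In particular $C^\ast_{red}(L)$ is MF and the semigroup ${\rm Ext}(C^\ast_{red}(L))$ is not a group.
\end{theo}

\noindent In case (ii), the lattices defined by quadratic forms are covered by \cite{MT23,GKMP26}. The new ones are those defined by skew-Hermitian forms over quaternion algebras.

\subsection{The Case of Congruence Towers}
\label{ssect-towers}

\noindent The following notation is used throughout. The space $\XM$ is either the real hyperbolic space of dimension $n\geq2$, with curvature $-1$, or the complex hyperbolic space of complex dimension $n\geq2$, with sectional curvatures in $[-4,-1]$. Its volume entropy is $h=n-1$ or $h=2n$ respectively. Let $\GG\subseteq{\rm SL}_{n_0}$ be a simply connected, almost $\QM$-simple algebraic group over $\QM$, such that the connected Lie group $G=\GG(\RM)$ has symmetric space $\XM$. Compact factors are allowed. Let $\Gamma(m)$ be the kernel of the reduction of $\GG(\ZM)$ modulo $m$. Finally, $\Gamma\subseteq \GG(\ZM)$ is a torsion free subgroup containing some $\Gamma(m_0)$, and it is assumed that

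\vspace{.1cm}

\begin{itemize}
\item[(H)] $M=\Gamma\backslash\XM$ carries a nonzero square integrable harmonic $1$-form.
\end{itemize}

\vspace{.1cm}

\noindent Here harmonic means closed and co-closed. If $M$ is compact, (H) says that $b_1(M)>0$.

\vspace{.1cm}

\noindent For a character $\chi$ of a finite index subgroup of $\Gamma$, let $\rho_\chi$ denote the induced representation of $\Gamma$. Let $\mu_q\subseteq\SM^1$ be the group of $q$-th roots of unity. The main result, proved in Section~\ref{sect-proof}, is the following.

\begin{theo}
\label{th-main}
Under (H), there is a multiple $m\geq 2$ of $m_0$ with the following property. Let $\Gamma_j=\Gamma(m^j)$ and let the compact group $K_j=\Hom(\Gamma_j,\SM^1)$ carry its Haar probability. Then for all $a\in\CM[\Gamma]$ and $\epsilon>0$ there is $c>0$ such that, for $j$ large,
$${\rm Prob}\Big\{\chi\in K_j\,;\;\big|\,\|\rho_\chi(a)\|-\|\lambda(a)\|\,\big|>\epsilon\Big\}\;\leq\; e^{-cj^3}\,.$$
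If $M$ is compact, the same holds for $K_j=\Hom(\Gamma_j,\mu_{q_j})$, for any sequence of primes $q_j\geq j^4$.
\end{theo}

\noindent It suffices to test strong convergence on the countably many $a$ with coefficients in $\QM+\imath\QM$. So, by the Borel--Cantelli Lemma, if each $\chi_j\in K_j$ is Haar distributed, then $(\rho_{\chi_j})$ converges strongly almost surely.

\vspace{.2cm}

\begin{pf}[Proof of Theorem~\ref{th-lattices}]
The lattice $L$ is commensurable with the isomorphic image of a group $\Gamma$ as above, and (H) holds once $\Gamma$ is replaced by a suitable smaller congruence subgroup. Indeed, the existence of a congruence subgroup with $b_1>0$ is due to Kazhdan \cite{Ka77} and Shimura \cite{Sh79} in case (i), and to Millson, Li, Li--Millson and Raghunathan--Venkataramana \cite{Mi76,Li92,LM93,RV93} in case (ii). For a non-compact ball quotient of dimension $n\geq2$, every class of degree $1$ has a square integrable harmonic representative \cite{Zu82}.

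\vspace{.1cm}

\noindent Theorem~\ref{th-main} gives characters $\chi_j$ such that $(\rho_{\chi_j})$ converges strongly. Since $\Gamma_j$ is finitely generated, the characters of finite order are dense in $\Hom(\Gamma_j,\SM^1)$. Thus $\chi_j$ can be replaced by a character of finite order, while moving the images of a fixed finite generating set of $\Gamma$ by less than $1/j$. The new sequence still converges strongly and has finite images. Both properties are preserved by restriction to a subgroup and by induction to a finite index overgroup (\cite{LoM25}, Lemma~7.1). This gives the sequence for $L$. Since $L$ is not amenable, the statement about ${\rm Ext}$ follows by an argument of Voiculescu (see \cite{HT05}, Remark~8.6).
\end{pf}

\begin{rem}
{\em Nothing is claimed for non-arithmetic lattices, or for arithmetic lattices all of whose congruence subgroups have $b_1=0$. In particular the method does not apply to groups with property (T). The representations obtained are monomial. They are not permutation representations.}
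\end{rem}

\subsection{What Happens to the Laplacian~?}

\noindent Let $M_j=\Gamma_j\backslash\XM$. A character $\chi$ of $\Gamma_j$ defines a flat Hermitian line bundle on $M_j$. Let $\Delta^k_\chi$ be the Hodge Laplacian on $k$-forms with values in this bundle, and let $\Delta^k_\XM$ be the Hodge Laplacian of $\XM$. It is well known that $\spec(\Delta^0_\XM)=[h^2/4,\infty)$.

\begin{coro}
\label{cor-spec}
Let $M$ be compact with $b_1(M)>0$, and let $\chi_j\in K_j$ be Haar distributed. Then almost surely, for every $k$,
$$\lim_{j\to\infty}\spec(\Delta^k_{\chi_j})\cup\{\infty\}=\spec(\Delta^k_\XM)\cup\{\infty\}$$
in the Hausdorff topology on the closed subsets of $[0,\infty]$. In particular the lowest eigenvalue of $\Delta^0_{\chi_j}$ converges to $h^2/4$, namely to $n^2$ in the complex case.
\end{coro}

\begin{pf}
Only the strong convergence of $(\rho_{\chi_j})$ will be used. Let $\phi$ be an even Schwartz function with compactly supported Fourier transform. By finite propagation speed, $\phi\big((\Delta^k_\XM)^{1/2}\big)$ has a smooth invariant kernel, vanishing beyond a fixed distance from the diagonal. Cutting $\XM$ into translates of a bounded fundamental domain of $\Gamma$ gives unitary equivalences
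$$\phi\big((\Delta^k_\chi)^{1/2}\big)\simeq\sum_\gamma b_\gamma\otimes\rho_\chi(\gamma)\,,\hspace{1cm}
\phi\big((\Delta^k_\XM)^{1/2}\big)\simeq\sum_\gamma b_\gamma\otimes\lambda(\gamma)\,.$$
The sums are finite, and the $b_\gamma$ are compact operators independent of $j$ and $\chi$. Along every subsequence, strong convergence defines an injective $\ast$-homomorphism from $C^\ast_{red}(\Gamma)$ into $\prod M_{d_j}(\CM)/\bigoplus M_{d_j}(\CM)$, which is therefore completely isometric. Hence the norms converge for matrix coefficients, and by approximation for compact ones. So $\|\phi((\Delta^k_{\chi_j})^{1/2})\|\to\|\phi((\Delta^k_{\XM})^{1/2})\|$. By density this holds for all $\phi\in C_0([0,\infty))$. Consequently the spectra eventually miss each compact set missing $\spec(\Delta^k_\XM)$, and meet each open set meeting it.
\end{pf}

\noindent Without a twist, congruence manifolds can have nonzero eigenvalues well below $h^2/4$ \cite{BLS92}. The next result shows that they have very large covers with essentially no further exceptional spectrum. An eigenvalue of a cover of $M_j$ is called {\em new} if it has an eigenfunction orthogonal to the functions lifted from $M_j$.

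\begin{coro}
\label{cor-covers}
Let $M$ be compact with $b_1(M)>0$. For $j$ large there are connected Abelian covers $M'_j\to M_j$, of degree at least $2^{j^2}$, all of whose new eigenvalues on functions are at least $h^2/4-o(1)$. For every $\epsilon>0$ and $j$ large, $M_j'$ has at most $\exp\big(C\sqrt{\log{\rm vol}(M'_j)}\big)$ eigenvalues below $h^2/4-\epsilon$, where $C$ does not depend on $j$ or $\epsilon$.
\end{coro}

\begin{pf}
Let $q_j\in[j^4,2j^4]$ be prime and let $j^2$ characters $\chi_{j,i}$ be chosen independently and uniformly in $\Hom(\Gamma_j,\mu_{q_j})$. For $0\neq t\in(\ZM/q_j\ZM)^{j^2}$, the character $\chi_j^t=\prod_i\chi_{j,i}^{t_i}$ is uniform as well. The series $\sum_j q_j^{j^2}e^{-cj^3}$ converges for each $c>0$. Hence, almost surely, $(\rho_{\chi_j^{t_j}})$ converges strongly for {\em every} choice of nonzero $t_j$. By the previous proof, the lowest eigenvalue of $\Delta^0_{\chi_j^t}$ converges to $h^2/4$ uniformly in $t\neq0$. In particular no $\chi_j^t$ is trivial for $j$ large. Thus the common kernel of the $\chi_{j,i}$ defines a cover of degree $q_j^{j^2}$, whose new spectrum is the union of the spectra of the $\Delta^0_{\chi_j^t}$. Finally, the heat kernel of $M_j$ is bounded by that of $M$. So $M_j$ has $O({\rm vol}(M_j))\leq e^{O(j)}$ eigenvalues below $h^2/4$, which gives the count.
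\end{pf}

\subsection{Earlier Methods: a Review}

\subsubsection{Random Matrices}
Strong convergence for free groups is due to Haagerup and Thorbj\o rnsen \cite{HT05}, and to Bordenave and Collins \cite{BC19} for random permutations. Hide and Magee \cite{HM23} discovered its consequences for hyperbolic surfaces. The passage to the Laplacian in Corollary~\ref{cor-spec} is a variant of their argument and of \cite{MT23}.

\subsubsection{Combination Theorems}
Louder and Magee \cite{LoM25} treated limit groups, and Magee and Thomas \cite{MT23} right-angled Artin groups. Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP26} treated doubles over separable subgroups and graph products, and obtained finite images for all virtually special groups. These are the results closest to Theorem~\ref{th-lattices}. They all reduce to strong convergence theorems in the free case. No such theorem is used below.

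\subsubsection{Random Twists}
Mohanty, O'Donnell and Paredes \cite{MOP20} proved by a trace computation that a random signing of a regular graph is almost Ramanujan, under a hypothesis on its short cycles. Theorem~\ref{th-main} is an analog of this result, with amenability in place of the counting of paths. For double covers of hyperbolic surfaces, see \cite{HP26}.

\subsubsection{Other Ingredients}
Hecke translates of one cohomology class were used by Agol \cite{Ag06} and Venkataramana \cite{Ve08} to produce large Betti numbers. The affine action of Section~\ref{ssect-infinity} comes from the induction of a cocycle, as in \cite{Sha00}, and the linear growth of its squared displacement goes back to \cite{FH74}. Definition~\ref{def-amen} is a form of amenability for groupoids \cite{AR00}, and of Yu's property A \cite{Yu00}.

\section{Arithmetic Quotients: a Reminder}

\noindent A point $o\in\XM$ is fixed, and $|z|=\dist(o,z)$. The ball $\{|z|\leq R\}$ is denoted by $B_R$. Let $Y=\Gamma\backslash G$, with invariant probability $\nu_\infty$, and let $(U_g\phi)(y)=\phi(yg)$. The Lie algebra $\mathfrak g$ of $G$ and its enveloping algebra act on smooth functions by differentiating $U$. The letter $C$ denotes constants independent of $j$, which may change from line to line.

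\subsection{Harmonic Forms}

\noindent Let $\omega$ be a real form given by (H). If $M$ is compact, it is chosen with integer periods, which is possible by Hodge theory. Its lift to $\XM$ equals $df$, where $f$ is a harmonic function satisfying
$$f(\gamma z)=f(z)+\per(\gamma)\,,\hspace{2cm}\gamma\in\Gamma\,,$$
for a homomorphism $\per:\Gamma\to\RM$. For $Z\in\mathfrak g$, a smooth function on $Y$ is defined by
$$\omega_Z(\Gamma g)=\frac{d}{dt}\Big|_{t=0}f\big(g\exp(tZ)o\big)\,.$$

\begin{lemma}
\label{lem-int}
There is $r\in(1,2]$ such that the $\omega_Z$ and all their derivatives belong to $L^{2r}(Y,\nu_\infty)$.
\end{lemma}

\begin{pf}
This is obvious if $M$ is compact. In general, the components of a square integrable harmonic form are square integrable automorphic forms \cite{BG83}. On a Siegel set, an automorphic form is bounded in terms of the finitely many exponents of its constant terms, and square integrability amounts to strict inequalities on these exponents (\cite{MW95}, I.4.1 and I.4.11). Hence $\omega_Z\in L^{2r}$ for some $r>1$. By a theorem of Harish-Chandra, $\omega_Z=\int_G\varphi(g)U_g\omega_Z\,dg$ for some $\varphi\in C_c^\infty(G)$. Differentiating $\varphi$ gives the claim for the derivatives.
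\end{pf}

\subsection{Hecke Measures}

\noindent For $g_0\in\GG(\QM)$, let $\Gamma g_0\Gamma=\bigsqcup_{i=1}^s\Gamma g_i$. The corresponding Hecke operator is
$$(T\phi)(\Gamma g)=\frac1s\sum_{i=1}^s\phi(\Gamma g_ig)\,.$$
It is a Markov operator, it preserves $\nu_\infty$, and it commutes with all $U_g$.

\begin{theo}[\cite{COU01,Cl03}, see also \cite{GMO08}]
\label{th-hecke}
There is $g_0\in\GG(\QM)$ such that $T$ has norm $\theta<1$ on the orthogonal complement of the constants in $L^2(Y,\nu_\infty)$.
\end{theo}

\noindent This is a weak form of the equidistribution of Hecke points. For the groups in Theorem~\ref{th-lattices} it only requires strong approximation and the uniform decay of matrix coefficients at one split prime, where the local rank is at least $2$.

\vspace{.1cm}

\noindent Such a $g_0$ is now fixed. Let $m_1\geq2$ be a multiple of $m_0$ such that $m_1g_0$ and $m_1g_0^{-1}$ are integer matrices. The integer in Theorem~\ref{th-main} is $m=m_1^3$. The groups $\Gamma_j=\Gamma(m^j)$ are normal in $\Gamma$, they decrease to $\{1\}$, and
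\begin{equation}
\label{eq-index}
d_j=[\Gamma:\Gamma_j]\leq e^{Cj}\,.
\end{equation}
For $j\geq1$, let $\nu_j$ be the finitely supported probability on $Y$ given by $\nu_j(\phi)=(T^j\phi)(y_0)$, where $y_0$ is the coset $\Gamma$.

\begin{lemma}
\label{lem-hecke}
(i) The measure $\nu_j$ is invariant under the right action of $\Gamma$.

\noindent (ii) If $\Gamma g$ is in the support of $\nu_j$, then $g\Gamma_jg^{-1}\subseteq\Gamma$.

\noindent (iii) There is $\delta_0>0$ such that, for smooth $\phi$,
$$|\nu_j(\phi)-\nu_\infty(\phi)|\leq Ce^{-\delta_0j}\sum_D\|D\phi\|_{L^r(\nu_\infty)}\,,$$
where $D$ runs over the monomials of degree at most $\dim G$ in a fixed basis of $\mathfrak g$.
\end{lemma}

\begin{pf}
(i) This holds because $T$ commutes with $U_\gamma$ and $y_0\gamma=y_0$.

\vspace{.1cm}

\noindent (ii) Here $g\in(\Gamma g_0\Gamma)^j$, so $m_1^jg$ and $m_1^jg^{-1}$ are integer matrices. If $\gamma\equiv1$ modulo $m_1^{3j}$, then $g\gamma g^{-1}$ is an integer matrix congruent to $1$ modulo $m_1^j$. Thus it belongs to $\Gamma(m_0)\subseteq\Gamma$.

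\vspace{.1cm}

\noindent (iii) The right hand side can be assumed finite. Let $P\phi=\nu_\infty(\phi)1$. The operator $T^j-P$ has norm at most $2$ on $L^1$ and at most $\theta^j$ on $L^2$. By interpolation its norm on $L^r$ is at most $2e^{-\delta_0j}$ for some $\delta_0>0$. It commutes with right translations, hence $D(T^j-P)\phi=(T^j-P)D\phi$. The Sobolev inequality on a fixed neighborhood of $y_0$, applied to $(T^j-P)\phi$, finishes the proof.
\end{pf}

\section{The Abel--Jacobi Field}

\noindent This Section introduces a family of affine actions of $\Gamma$ indexed by $\oNM=\NM\cup\{\infty\}$. The member at infinity can be computed explicitly. The others are finite dimensional, and they are close to it on balls of radius proportional to $j$.

\subsection{Definition}

\noindent For $j\in\oNM$, let $\Hh_j$ be the real Hilbert space $L^2(Y,\nu_j;\RM)$.

\begin{defini}
The Abel--Jacobi map $F_j:\XM\to\Hh_j$ is defined by
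$$F_j(z)(\Gamma g)=f(gz)-f(go)\,.$$
Its covariance is the bilinear form $C_j(z,z')$ on $T_z\XM\times T_{z'}\XM$ given by $(X,X')\mapsto\langle dF_j(X),dF_j(X')\rangle$.
\end{defini}

\noindent The formula does not depend on the representative $g$, and $F_j(o)=0$. If $X$ is the velocity of $t\mapsto g\exp(tZ)o$ at $t=0$, then
\begin{equation}
\label{eq-dF}
dF_j(X)=U_g\omega_Z\,.
\end{equation}
Integrating this identity and using Lemma~\ref{lem-int} shows that $F_\infty$ does take values in $\Hh_\infty$ and is smooth. Each $F_j$ is harmonic, since $f$ is. The definition gives
\begin{equation}
\label{eq-equiv}
F_j(\gamma z)=U_\gamma F_j(z)+F_j(\gamma o)\,.
\end{equation}
By Lemma~\ref{lem-hecke}~(i), the formula $\gamma\cdot v=U_\gamma v+F_j(\gamma o)$ defines an action of $\Gamma$ on $\Hh_j$ by affine isometries, for which $F_j$ is equivariant. For $j=\infty$ this holds for the whole group $G$.

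\vspace{.1cm}

\noindent Each $v\in\Hh_j$ defines a harmonic $1$-form on $\XM$, namely
$$\alpha_v=\langle v,dF_j\rangle\,.$$
The form attached to $v=F_j(\gamma o)$ will be denoted by $\beta_{j,\gamma}$. By eq.~\eqref{eq-equiv},
\begin{equation}
\label{eq-alpha}
\alpha_{\gamma\cdot v}=\gamma_\ast\alpha_v+\beta_{j,\gamma}\,.
\end{equation}
From now on $p=2h+2$, and $\|\cdot\|_p$ is the norm of $L^p(\XM)$, for functions or for forms.

\subsection{The Fiber at Infinity}
\label{ssect-infinity}

\begin{proposi}
\label{prop-infty}
There are $C,c_1>0$ such that

(i) $\|C_\infty(z,z')\|\leq Ce^{-\dist(z,z')}$ for all $z,z'\in\XM$,

(ii) $\|\beta_{\infty,\gamma}\|_p\geq c_1|\gamma o|^{1/p}$ whenever $|\gamma o|\geq1$.
\end{proposi}

\begin{pf}
The group $G$ is transitive on pairs of points at a given distance. Hence there is a function $\psi$ with
$$\|F_\infty(z)-F_\infty(z')\|^2=\psi(\dist(z,z'))\,.$$
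Since $F_\infty$ is harmonic, ${\rm div}\,{\rm grad}\,\|F_\infty\|^2=2|dF_\infty|^2$. This is a constant $b$ by equivariance, and $b>0$ because $\omega\neq0$. The area $S(t)$ of a sphere of radius $t$ is proportional to $\sinh^{n-1}t$ in the real case, and to $\sinh^{2n-1}t\,\cosh t$ in the complex case. The divergence theorem gives
$$\psi'(t)=\frac{b}{S(t)}\int_0^tS(s)\,ds\,,\hspace{2cm}\psi''=b-\frac{S'}{S}\,\psi'\,.$$
Therefore $\psi'>0$ on $(0,\infty)$, and $\psi'(t)=O(t)$, $\psi''(t)=O(1)$ near $0$. At infinity, $\psi'(t)=b/h+O(e^{-t})$ and $\psi''(t)=O(e^{-t})$.

\vspace{.1cm}

\noindent (i) Let $t=\dist(z,z')$. For $t\leq1$ the Cauchy--Schwarz inequality suffices. Otherwise, for unit vectors $X$ at $z$ and $X'$ at $z'$,
$$-2\,C_\infty(z,z')(X,X')=XX'\psi(t)=\psi''(t)\,(Xt)(X't)+\psi'(t)\,XX't\,.$$
Here $|Xt|,|X't|\leq 1$. The Jacobi fields along the geodesic from $z$ to $z'$ show that the mixed Hessian of the distance is diagonal in a parallel frame. Its entries have modulus $0$, $1/\sinh t$ or $2/\sinh 2t$. So $|XX't|\leq1/\sinh t$, and (i) follows.

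\vspace{.1cm}

\noindent (ii) By polarization, $\beta_{\infty,\gamma}$ is the differential of $z\mapsto\frac12\big(\psi(|z|)-\psi(\dist(z,\gamma o))\big)$. At the point of the segment $[o,\gamma o]$ at distance $t$ from $o$, its value on the unit tangent vector is
$$\tfrac12\big(\psi'(t)+\psi'(|\gamma o|-t)\big)\;\geq\;\tfrac12\inf_{s\geq1/2}\psi'(s)\;=\;c_2>0\,.$$
The Hessian of $z\mapsto\psi(|z|)$ has eigenvalues among $\psi''(t)$, $\psi'(t)\coth t$ and $2\psi'(t)\coth 2t$, where $t=|z|$. These are bounded. Hence $|\beta_{\infty,\gamma}|$ is Lipschitz, uniformly in $\gamma$. So it exceeds $c_2/2$ on a tube of fixed radius around the segment. The volume of this tube is at least a constant times $|\gamma o|$.
\end{pf}

\subsection{The Finite Fibers}

\begin{proposi}
\label{prop-finite}
There is $c_0>0$ such that, with $R_j=c_0j$, the following hold for $j\in\NM$.

(i) $\|C_j(z,z')-C_\infty(z,z')\|\leq Ce^{-2R_j}$ for $z,z'\in B_{R_j}$.

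(ii) For each $\gamma\in\Gamma$, the sequence $\|F_j(\gamma o)\|$ is bounded and $\beta_{j,\gamma}\to\beta_{\infty,\gamma}$ pointwise.

(iii) $\|\alpha_v\|_{L^p(B_{R_j})}\leq C\|v\|$ for all $v\in\Hh_j$.
\end{proposi}

\begin{pf}
(i) Let $z=go$ and $z'=g'o$. By eq.~\eqref{eq-dF}, the value of $C_j(z,z')$ on two unit vectors is $\nu_j(\phi)$, where $\phi=(U_g\omega_Z)(U_{g'}\omega_{Z'})$ and $Z,Z'$ lie in a fixed bounded subset of $\mathfrak g$. Now $DU_g=U_g\,{\rm Ad}(g^{-1})(D)$ and $\|{\rm Ad}(g^{-1})\|\leq Ce^{C|z|}$. The Leibniz rule, H\"older's inequality and Lemma~\ref{lem-int} give
$$\sum_D\|D\phi\|_{L^r}\leq Ce^{c_3(|z|+|z'|)}$$
for some $c_3>0$. By Lemma~\ref{lem-hecke}~(iii), the choice $c_0=\delta_0/(2c_3+2)$ works.

\vspace{.1cm}

\noindent (ii) The vector $F_j(\gamma o)$ is the integral of $dF_j$ along $[o,\gamma o]$. So $\|F_j(\gamma o)\|^2$ and $\beta_{j,\gamma}(z)$ are integrals of $C_j$ over fixed compact sets, and (i) applies.

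\vspace{.1cm}

\noindent (iii) The ball $B_{R_j}$ has diameter $2R_j$. By (i) and Proposition~\ref{prop-infty}~(i), $\|C_j(z,z')\|\leq Ce^{-\dist(z,z')}$ on this ball. Since $p/2>h$, the function $z'\mapsto e^{-\dist(z,z')}$ belongs to $L^{p/2}(\XM)$, with a norm independent of $z$. Let $X$ be a bounded measurable vector field supported in $B_{R_j}$, and let $1/p+1/p'=1$. Young's inequality for integral kernels gives
$$\Big\|\int dF_j(X(z))\,dz\Big\|^2\leq C\iint e^{-\dist(z,z')}|X(z)|\,|X(z')|\,dz\,dz'\leq C\|X\|_{p'}^2\,.$$
Hence $|\int\alpha_v(X)\,dz|\leq C\|v\|\,\|X\|_{p'}$, and (iii) follows by duality.
\end{pf}

\section{Amenable Clusters}

\subsection{A Continuity Principle}

\noindent Let $Q_j$ be a sequence of quotient groups of $\Gamma$, and let $\lambda_j$ be the representation of $\Gamma$ by left translations on $\ell^2(Q_j)$. A {\em cluster} is a finite subset $\Omega_j\subseteq Q_j$. The projection onto $\ell^2(\Omega_j)$ is denoted by $1_{\Omega_j}$.

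\begin{defini}
\label{def-amen}
The sequence $(\Omega_j)$ is called amenable if there is a multiple $\sigma$ of the regular representation of $\Gamma$ with the following property. Given a finite set $A\subseteq\Gamma$ and $\delta>0$, for $j$ large there are unit vectors $\eta_j(u)$, $u\in Q_j$, in the space of $\sigma$ such that
$$\|\eta_j(\gamma u)-\sigma(\gamma)\eta_j(u)\|\leq\delta\,,\hspace{2cm}\gamma\in A\,,\;u\in\Omega_j\,.$$
\end{defini}

\noindent The next statement is the counterpart for clusters of the upper semi-continuity in \cite{BBdN18}. Its proof is the standard argument by which an approximate invariant mean bounds a representation by the regular one.

\begin{proposi}
\label{prop-usc}
If $(\Omega_j)$ is amenable, then $\limsup_{j}\|\lambda_j(a)1_{\Omega_j}\|\leq\|\lambda(a)\|$ for all $a\in\CM[\Gamma]$.
\end{proposi}

\begin{pf}
Let $A$ be the support of $a$, and let $V$ be the isometry sending the basis vector $e_u$ of $\ell^2(Q_j)$ to $e_u\otimes\eta_j(u)$. If $\zeta\in\ell^2(\Omega_j)$ and $\gamma\in A$, then
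$$V\lambda_j(\gamma)\zeta-(\lambda_j\otimes\sigma)(\gamma)V\zeta=\sum_{u\in\Omega_j}\zeta(u)\,e_{\gamma u}\otimes\big(\eta_j(\gamma u)-\sigma(\gamma)\eta_j(u)\big)$$
has norm at most $\delta\|\zeta\|$. By Fell's absorption principle, $\lambda_j\otimes\sigma$ is a multiple of $\lambda$. Hence $\|\lambda_j(a)\zeta\|\leq(\|\lambda(a)\|+\delta\|a\|_{\ell^1})\|\zeta\|$.
\end{pf}

\subsection{A Weighted Norm}

\noindent The approximate invariant mean will be built on large balls of the spaces $\Hh_j$. Let
$$\varepsilon_j=j^{-1/2}\,,\hspace{1.5cm}\kappa_j(z)=\max\big\{e^{-\varepsilon_j|z|}-e^{-\varepsilon_jR_j/2},\,0\big\}\,.$$
Then $0\leq\kappa_j\leq1$, the support of $\kappa_j$ is $B_{R_j/2}$, and $\kappa_j\to1$ pointwise. For $v\in\Hh_j$, let
$$\xi(v)=\kappa_j\,|\alpha_v|\in L^p(\XM)\,,\hspace{1.5cm}N(v)=\|\xi(v)\|_p\,.$$
The dependence on $j$ is left implicit. The group $\Gamma$ acts on functions by $(\gamma\xi)(z)=\xi(\gamma^{-1}z)$.

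\begin{lemma}
\label{lem-step}
For each $\gamma\in\Gamma$ there is $C_\gamma>0$ such that, for $j$ large and all $v\in\Hh_j$ with $\|v\|\leq2j^4$,

(i) $\|\xi(\gamma\cdot v)-\gamma\xi(v)\|_p\leq C_\gamma\big(1+\varepsilon_jN(v)\big)$,

(ii) $\|\kappa_j\beta_{j,\gamma}\|_p\leq N(\gamma\cdot v)+N(v)+C_\gamma\varepsilon_j\big(1+N(v)\big)$.
\end{lemma}

\begin{pf}
Since $\big||\gamma z|-|z|\big|\leq|\gamma o|$,
$$|\kappa_j(\gamma z)-\kappa_j(z)|\leq\big(e^{\varepsilon_j|\gamma o|}-1\big)e^{-\varepsilon_j|z|}\leq C_\gamma\varepsilon_j\big(\kappa_j(z)+e^{-\varepsilon_jR_j/2}\big)\,.$$
For $j$ large, the left hand side vanishes outside $B_{R_j}$. By Proposition~\ref{prop-finite}~(iii),
$$e^{-\varepsilon_jR_j/2}\,\|\alpha_v\|_{L^p(B_{R_j})}\leq Cj^4e^{-c_0\sqrt j/2}\leq1$$
for $j$ large. A change of variables then gives
\begin{equation}
\label{eq-cut}
\big\|\kappa_j|\gamma_\ast\alpha_v|-\gamma\xi(v)\big\|_p=\big\|(\kappa_j\circ\gamma-\kappa_j)\,\alpha_v\big\|_p\leq C_\gamma\varepsilon_j\big(1+N(v)\big)\,.
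\end{equation}
By eq.~\eqref{eq-alpha}, the functions $\xi(\gamma\cdot v)$ and $\kappa_j|\gamma_\ast\alpha_v|$ differ by at most $\kappa_j|\beta_{j,\gamma}|$. The latter is bounded in $L^p$, by Proposition~\ref{prop-finite}~(ii) and (iii). With eq.~\eqref{eq-cut} this gives (i), after enlarging $C_\gamma$. Eq.~\eqref{eq-alpha} also gives $\kappa_j|\beta_{j,\gamma}|\leq\xi(\gamma\cdot v)+\kappa_j|\gamma_\ast\alpha_v|$, and (ii) follows from eq.~\eqref{eq-cut}.
\end{pf}

\noindent By (i), the normalized function $\xi(v)/N(v)$ is almost equivariant where $N$ is large. The next Lemma says that the action becomes proper where $N$ is bounded.

\begin{lemma}
\label{lem-proper}
For each $B>0$ there is a finite symmetric set $E\subseteq\Gamma$, containing $1$, with the following property. If $\gamma\notin E$, then for $j$ large, depending on $\gamma$, no $v\in\Hh_j$ with $\|v\|\leq2j^4$ satisfies both $N(v)\leq3B$ and $N(\gamma\cdot v)\leq3B$.
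\end{lemma}

\begin{pf}
Let $E$ be the set of $\gamma$ with $|\gamma o|\leq\max\{1,(7B/c_1)^p\}$. For $\gamma\notin E$, Fatou's Lemma, Proposition~\ref{prop-finite}~(ii) and Proposition~\ref{prop-infty}~(ii) give
$$\liminf_{j\to\infty}\|\kappa_j\beta_{j,\gamma}\|_p\geq\|\beta_{\infty,\gamma}\|_p\geq7B\,.$$
If such a $v$ existed for infinitely many $j$, Lemma~\ref{lem-step}~(ii) would bound this lower limit by $6B$.
\end{pf}

\subsection{The Approximate Invariant Mean}

\noindent Let $\sigma$ be the representation of $\Gamma$ on $\ell^2(\Gamma)\oplus L^2(\XM)$ by translations. It is a multiple of $\lambda$, because $\Gamma$ acts freely and properly on $\XM$.

\begin{theo}
\label{th-mean}
Let $A\subseteq\Gamma$ be finite and let $\delta>0$. For $j$ large, there is a map $\eta$ from $\Hh_j$ into the unit sphere of $\ell^2(\Gamma)\oplus L^2(\XM)$ such that
$$\|\eta(\gamma\cdot v)-\sigma(\gamma)\eta(v)\|\leq\delta\,,\hspace{2cm}\gamma\in A\,,\;\|v\|\leq j^4\,.$$
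\end{theo}

\begin{pf}
It can be assumed that $A$ is symmetric. Let $C_A=\max_{\gamma\in A}C_\gamma$. A number $B\geq4C_A$ is fixed, to be chosen at the end, and $E$ is given by Lemma~\ref{lem-proper}. Throughout, $j$ is large in terms of $A$ and $B$, while $\gamma\in A$ and $\|v\|\leq j^4$. Then $\|\gamma\cdot v\|\leq2j^4$ by Proposition~\ref{prop-finite}~(ii).

\vspace{.1cm}

\noindent (i) {\em The region where $N$ is bounded.} If $w\in\Hh_j$ and $N(w)\leq3B$, the set
$$I(w)=\{x\in E\,;\,N(x^{-1}\cdot w)\leq3B\}$$
contains $1$. Let $\eta_0(w)\in\ell^2(\Gamma)$ be its normalized characteristic function. For the other $w$, let $\eta_0(w)$ be any unit vector.

Let $N(v)\leq3B$ and $N(\gamma\cdot v)\leq3B$, and let $x\in I(v)$. The element $(\gamma x)^{-1}$ maps $\gamma\cdot v$ to $x^{-1}\cdot v$, and $N\leq3B$ at both points. It belongs to the fixed finite set $EA$. So Lemma~\ref{lem-proper} forces $\gamma x\in E$ for $j$ large, uniformly in $v$. Hence $\gamma I(v)\subseteq I(\gamma\cdot v)$. Exchanging the roles of $v$ and $\gamma\cdot v$ gives equality. Thus
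\begin{equation}
\label{eq-in}
\eta_0(\gamma\cdot v)=\lambda(\gamma)\eta_0(v)\hspace{1cm}\mbox{if }\;N(v)\leq 3B\,,\;N(\gamma\cdot v)\leq3B\,.
\end{equation}

\vspace{.1cm}

\noindent (ii) {\em The region where $N$ is large.} If $N(w)>0$, let $\eta_1(w)=(\xi(w)/N(w))^{p/2}$. This is a unit vector of $L^2(\XM)$. If $N(w)=0$, let $\eta_1(w)$ be any unit vector. For nonnegative unit vectors $\xi,\xi'\in L^p$, the mean value theorem and H\"older's inequality give
$$\|\xi^{p/2}-\xi'^{\,p/2}\|_2\leq\tfrac p2\,\|\max\{\xi,\xi'\}\|_p^{p/2-1}\,\|\xi-\xi'\|_p\leq p\,\|\xi-\xi'\|_p\,.$$
In any normed space, nonzero vectors satisfy $\big\|x/\|x\|-y/\|y\|\big\|\leq2\|x-y\|/\|y\|$. If $N(v)\geq B$, Lemma~\ref{lem-step}~(i) shows that $N(\gamma\cdot v)>0$, and then that
\begin{equation}
\label{eq-out}
\|\eta_1(\gamma\cdot v)-\gamma\eta_1(v)\|_2\leq2pC_A\big(B^{-1}+\varepsilon_j\big)\hspace{1cm}\mbox{if }\;N(v)\geq B\,.
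\end{equation}

\vspace{.1cm}

\noindent (iii) {\em Gluing.} Let $\vartheta(w)$ equal $0$ if $N(w)\leq B$, equal $\pi/2$ if $N(w)\geq2B$, and be affine in $N(w)$ in between. Let
$$\eta(w)=\cos\vartheta(w)\,\eta_0(w)\,\oplus\,\sin\vartheta(w)\,\eta_1(w)\,.$$
By Lemma~\ref{lem-step}~(i), $|N(\gamma\cdot v)-N(v)|\leq C_A(1+\varepsilon_jN(v))$. If $N(v)\leq3B$, this is at most $2C_A$. If $N(v)\geq3B$, it implies $N(\gamma\cdot v)\geq2B$. In both cases
$$|\vartheta(\gamma\cdot v)-\vartheta(v)|\leq\pi C_A/B\,.$$
Replacing $\vartheta(\gamma\cdot v)$ by $\vartheta(v)$ in $\eta(\gamma\cdot v)$ therefore gives
\begin{eqnarray*}
\|\eta(\gamma\cdot v)-\sigma(\gamma)\eta(v)\|&\leq&\pi C_A/B+\cos\vartheta(v)\,\|\eta_0(\gamma\cdot v)-\lambda(\gamma)\eta_0(v)\|\\
&&+\;\sin\vartheta(v)\,\|\eta_1(\gamma\cdot v)-\gamma\eta_1(v)\|\,.
\end{eqnarray*}
If $\cos\vartheta(v)\neq0$, then $N(v)<2B$ and $N(\gamma\cdot v)\leq3B$. So the second term vanishes by eq.~\eqref{eq-in}. If $\sin\vartheta(v)\neq0$, then $N(v)>B$ and eq.~\eqref{eq-out} applies. The total is at most $(\pi+2p)C_A/B+2pC_A\varepsilon_j$. This is less than $\delta$ if first $B$, and then $j$, is large enough.
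\end{pf}

\section{Proof of Theorem~\ref{th-main}}
\label{sect-proof}

\noindent The two choices of $K_j$ are treated together. The first step transfers Theorem~\ref{th-mean} to balls in the Abelian cover. The upper bound on $\|\rho_\chi(a)\|$ then follows from a single moment. The lower bound holds for every character.

\subsection{The Clusters}

\noindent Let $\Lambda_j$ be the common kernel of the characters in $K_j$. It equals $[\Gamma_j,\Gamma_j]$ in the first case, and $[\Gamma_j,\Gamma_j]\,\Gamma_j^{q_j}$ in the second. It is characteristic in $\Gamma_j$, hence normal in $\Gamma$. Let $Q_j=\Gamma/\Lambda_j$. Let $\ell$ be the word length for a finite generating set of $\Gamma$, and let
$$\Omega_j=\{\gamma\Lambda_j\,;\,\ell(\gamma)\leq j^3\}\subseteq Q_j\,.$$

\begin{lemma}
\label{lem-descent}
For $j$ large, $F_j(\gamma o)=0$ for all $\gamma\in\Lambda_j$ with $\ell(\gamma)\leq4j^3$.
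\end{lemma}

\begin{pf}
Let $\Gamma g$ be in the support of $\nu_j$. By Lemma~\ref{lem-hecke}~(ii), for $\gamma\in\Gamma_j$,
$$F_j(\gamma o)(\Gamma g)=f(g\gamma o)-f(go)=\per(g\gamma g^{-1})\,.$$
This is a homomorphism from $\Gamma_j$ to $\RM$, which settles the first case. In the second case $M$ is compact and $\per$ is integer valued. So for $\gamma\in\Lambda_j$ this number is an integer multiple of $q_j\geq j^4$. Its modulus is at most $\|\omega\|_\infty|\gamma o|\leq C\ell(\gamma)\leq4Cj^3$. Hence it vanishes for $j$ large.
\end{pf}

\begin{proposi}
\label{prop-clusters}
The sequence $(\Omega_j)$ is amenable.
\end{proposi}

\begin{pf}
For $u=x\Lambda_j$ with $\ell(x)\leq2j^3$, let $v(u)=F_j(xo)\in\Hh_j$. By Lemma~\ref{lem-descent} and eq.~\eqref{eq-equiv}, this does not depend on the choice of such an $x$. For $u\in\Omega_j$ and $\ell(\gamma)\leq j^3$, eq.~\eqref{eq-equiv} gives $v(\gamma u)=\gamma\cdot v(u)$. It also shows that $x\mapsto\|F_j(xo)\|$ is subadditive. By Proposition~\ref{prop-finite}~(ii), applied to the generators, $\|F_j(xo)\|\leq C\ell(x)$. Hence $\|v(u)\|\leq Cj^3\leq j^4$ on $\Omega_j$ for $j$ large.

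Given $A$ and $\delta$, let $\eta$ be as in Theorem~\ref{th-mean}. Let $\eta_j(u)=\eta(v(u))$ where $v(u)$ is defined, and let $\eta_j(u)$ be any unit vector elsewhere. These vectors satisfy Definition~\ref{def-amen}.
\end{pf}

\subsection{The upper semi-continuity}

\noindent Since $\Gamma_j$ is normal, $\Tr\,\rho_\chi(\gamma)=0$ for $\gamma\notin\Gamma_j$, while for $\gamma\in\Gamma_j$
$$\Tr\,\rho_\chi(\gamma)=\sum_{x\in\Gamma/\Gamma_j}\chi(x^{-1}\gamma x)\,.$$
The average of $\chi(\gamma)$ over $K_j$ is $1$ if $\gamma\in\Lambda_j$ and $0$ otherwise. As $\Lambda_j$ is normal in $\Gamma$, it follows that
\begin{equation}
\label{eq-trace}
\EM\,\Tr\,\rho_\chi(a')=d_j\,\langle e_1,\lambda_j(a')e_1\rangle\,,\hspace{2cm}a'\in\CM[\Gamma]\,,
\end{equation}
where $e_1\in\ell^2(Q_j)$ is the basis vector at the identity.

\vspace{.1cm}

\noindent Let $a\in\CM[\Gamma]$ and $\epsilon>0$. Let $\ell_0\geq1$ bound the word length on the support of $a^\ast a$, and let $k=\lfloor j^3/\ell_0\rfloor$. By Propositions~\ref{prop-usc} and \ref{prop-clusters}, for $j$ large
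$$\|\lambda_j(a^\ast a)1_{\Omega_j}\|\leq\big(\|\lambda(a)\|+\epsilon/2\big)^2\,.$$
The vectors $\lambda_j(a^\ast a)^ie_1$, for $0\leq i\leq k$, are supported in $\Omega_j$. So this bound can be applied $k$ times, and eq.~\eqref{eq-trace} gives
$$\EM\,\|\rho_\chi(a)\|^{4k}\leq\EM\,\Tr\,\rho_\chi\big((a^\ast a)^{2k}\big)=d_j\,\|\lambda_j(a^\ast a)^ke_1\|^2\leq d_j\big(\|\lambda(a)\|+\epsilon/2\big)^{4k}\,.$$
By Markov's inequality and eq.~\eqref{eq-index}, there is $c>0$ such that, for $j$ large,
\begin{equation}
\label{eq-upper}
{\rm Prob}\big\{\|\rho_\chi(a)\|>\|\lambda(a)\|+\epsilon\big\}\leq e^{Cj}\left(\frac{\|\lambda(a)\|+\epsilon/2}{\|\lambda(a)\|+\epsilon}\right)^{4k}\leq e^{-cj^3}\,.
\end{equation}

\subsection{The lower semi-continuity}

\noindent Let $\tau$ be the canonical trace of $C^\ast_{red}(\Gamma)$. Since it is faithful, there is an integer $i\geq1$ such that $\tau((a^\ast a)^i)^{1/2i}\geq\|\lambda(a)\|-\epsilon$. For $j$ large, the support of $(a^\ast a)^i$ meets $\Gamma_j$ at most in the identity. Then, for every $\chi\in K_j$,
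$$\|\rho_\chi(a)\|^{2i}\geq\frac1{d_j}\,\Tr\,\rho_\chi\big((a^\ast a)^i\big)=\tau\big((a^\ast a)^i\big)\,.$$
Hence $\|\rho_\chi(a)\|\geq\|\lambda(a)\|-\epsilon$. Together with eq.~\eqref{eq-upper}, this proves Theorem~\ref{th-main}.\hfill$\Box$

\end{document}
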